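\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bU}{\mathbb U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\gen}{\mathbf g}
\newcommand{\HM}{\mathrm{HM}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ric}{Ric}

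\begin{document}
\title{Hyperbolic energy at fixed conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the mass of asymptotically locally hyperbolic manifolds with
scalar curvature $R\ge -n(n-1)$ has a lower bound which depends only upon the
geometry at infinity, in dimension three and for spin manifolds of any higher
dimension. This settles a conjecture of Chru\'sciel, Delay and Wutte for these
manifolds. We further show that every conformal class of higher genus is the
infinity of a constant scalar curvature metric with negative mass and no
boundary, and we determine the infimum of the mass in each class up to
universal factors.
\end{abstract}

\tableofcontents

\section{Introduction}

In~\cite{CDW} Chru\'sciel, Delay and Wutte used gluings at infinity to produce
three-dimensional conformally compact asymptotically locally hyperbolic (ALH)
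manifolds which have scalar curvature $-6$, no boundary, a connected infinity
of higher genus, and negative mass. Chru\'sciel and Delay~\cite{CD} then
obtained horizons of prescribed topology together with any real value of the
mass. In both works the conformal class at infinity is an outcome of the
gluing, and is close to degenerating. This leaves two questions: which
conformal classes allow negative mass, and how negative can the mass be once
the class is fixed? Conjecture~6.1 of~\cite{CDW} asserts that the conformal
class determines a finite lower bound.

After recalling the definition of mass in Section~\ref{s2}, we prove in
Section~\ref{s3} that \emph{the conjecture holds for all three-dimensional
manifolds, and for all spin manifolds of higher dimension}. This is our first
main result, Theorem~\ref{T1}. No condition is imposed on the spin structure or
on the mass aspect function. The theorem allows black-hole boundaries,
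additional complete ends, and static backgrounds whose metric at infinity is
not Einstein.

In Section~\ref{s4} we turn to existence. We show that \emph{every compact
manifold of dimension $n\ge3$ whose boundary carries a negative Einstein metric
$h$ admits a metric with constant scalar curvature, conformal infinity $[h]$,
and negative mass}. In dimension three a second construction extracts a large
negative mass from each short geodesic of $h$. To state the outcome, let
$(\Sigma,h)$ be a closed oriented hyperbolic surface of genus $\gen$, let
$\ell_a$ be the lengths of its simple closed geodesics shorter than $1/2$, and
put
\begin{equation}\label{Eh}
 \cE(h):=\gen+\sum_a\ell_a^{-2}\,.
\end{equation}
Let $m_{\inf}(h)$ be the infimum of the mass over conformally compact manifolds
without boundary, with $R\ge-6$ and infinity $(\Sigma,[h])$. Then \emph{there
are universal constants $c,C>0$ such that}
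\begin{equation}\label{twosided}
 -C\,\cE(h)\le m_{\inf}(h)\le -c\,\cE(h)
\end{equation}
\emph{for every genus $\gen\ge2$ and every conformal class}. The upper bound is
realised by metrics with $R=-6$ on handlebodies. This is our second main
result, Corollary~\ref{C3}.

Let us compare this with what is known. Witten's argument~\cite{Witten} gives
$m\ge0$ when there are asymptotic Killing spinors~\cite{AD,Wang,CH}. Cheng and
Skenderis~\cite{CS} found that its boundary term diverges for general
boundary data. Chru\'sciel and Wutte~\cite{CW} recently used twistor spinors at
infinity to treat all metrics on the two-sphere, and on the two-torus with its
trivial spin structure; they note that this gives no information in higher
genus. Brendle and Hung~\cite{BH} proved the sharp Horowitz-Myers bound for
toroidal infinity when $3\le n\le7$, under a topological hypothesis. In higher
genus, Lee and Neves~\cite{LN} bound the supremum of the mass aspect function
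from below when it is nonpositive, which does not bound its integral. On the
existence side, Gravel~\cite{Gravel} obtains negative mass, with a minimal
boundary, by deforming quasi-Fuchsian ends.

Our proof of the lower bound removes the divergence from Witten's argument. We
solve the Witten equation for a large number of spinors at once, with boundary
values that embed the spin frame bundle of the background in a vector space.
Wherever the solution is close to the image of this embedding, it tells us
which point and which frame of the background to compare with. This allows us
to subtract the divergent terms by means of vector fields built from the
spinors alone. The resulting inequality is pointwise, so that no a priori
control of the metric is needed.

Some ingredients are borrowed. The boundary values come from the universal
connections of Narasimhan and Ramanan~\cite{NR}. Families of Witten spinors
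have been used to control geometry by Bray and Finster~\cite{BF}, and
subtracting a divergence to prove minimality is a classical device of the
calculus of variations. The first construction of Section~\ref{s4} is a version
of Wheeler's ``bag of gold'' (cf.~\cite{Marolf}). The second uses, as
does~\cite{CDW}, the metric of Horowitz and Myers~\cite{HM} as its source of
negative mass.

\section{Hyperbolic mass}\label{s2}

\subsection{The definition}

Throughout, $n\ge3$, metrics are smooth, and $(\Sigma,h)$ is a closed, possibly
disconnected, Riemannian manifold of dimension $n-1$. A \emph{static
background} consists of a metric and a function on $(0,x_0]\times\Sigma$,
\begin{equation}\label{bg}
 b=x^{-2}(dx^2+h_x)\,,\qquad h_x=h+O(x^2)\,,\qquad xV=1+O(x^2)\,,
\end{equation}
such that $R_b=-n(n-1)$ and $\nabla^b dV=V(\Ric_b+nb)$. The error terms are
required to keep their order under $x\partial_x$ and under derivatives along
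$\Sigma$. This covers static vacuum metrics with a Fefferman-Graham expansion.
When $\Ric_h=k(n-2)h$ with $k\in\{0,\pm1\}$, the background is understood to be
the Birmingham-Kottler one,
\begin{equation}\label{BK}
 b=\frac{dr^2}{r^2+k}+r^2h\,,\qquad V=\sqrt{r^2+k}\,,\qquad
 r=\frac1x-\frac{kx}4\,,\qquad x_0=1\,.
\end{equation}

Consider $(M,g)$ with an end identified with $(0,x_1]\times\Sigma$. Set $e=g-b$
and $\|e\|_1=|e|_b+|\nabla^be|_b$, and write $\cR=R_g+n(n-1)$. As
in~\cite{CH,CDW} we say that the end has \emph{well defined mass} if
\begin{equation}\label{decay}
 \|e\|_1=o(x^{n/2})\,,\qquad
 \int_{\{x\le x_1\}}V\big(\|e\|_1^2+|\cR|\big)\,d\mu_b<\infty\,.
\end{equation}
The mass is then the finite limit
\begin{equation}\label{mass}
 m=\lim_{\epsilon\to0}\oint_{x=\epsilon}\bU(e)(\nu)\,,\qquad
 \bU(e)=V(\Div_be-d\tr_be)-e(\nabla^bV,\cdot)+(\tr_be)\,dV\,,
\end{equation}
with $\nu=-x\partial_x$ and the area element of $b$. This is the quantity
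$H(V,b)$ of~\cite{CH,CDW}; other conventions differ by a positive factor. By the
static equations, the linearisation $\dot R$ of the scalar curvature at $b$
satisfies
\begin{equation}\label{lin}
 V\dot R(e)=\Div_b\bU(e)\qquad\text{for all } e\,.
\end{equation}
If $e_{ij}=x^n\mu_{ij}+o(x^n)$, with derivatives, in a $b$-orthonormal frame
whose last vector is $\nu$, then
\begin{equation}\label{aspect}
 m=\int_\Sigma\Big((n-1)\mu_{nn}+n\sum_{A<n}\mu_{AA}\Big)d\mu_h\,.
\end{equation}

\subsection{Scale functions}\label{ss22}

We need to follow the constants as $h$ degenerates. A \emph{scale function} is
any smooth $\lambda:\Sigma\to(0,x_0]$. Given one, we set
\[
 \tilde h=\lambda^{-2}h\,,\qquad t=x/\lambda\,.
\]
A constant is called \emph{uniform} if it depends only upon $n$, a lower bound
for the injectivity radius of $\tilde h$, and bounds on $\{t\le1\}$ for the
$\tilde h$-norms of
\begin{equation}\label{unif}
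 \mathrm{Riem}(\tilde h)\,,\qquad d\log\lambda\,,\qquad
 t^{-2}\lambda^{-2}(h_x-h)\,,\qquad t^{-2}(xV-1)
\end{equation}
and of finitely many of their derivatives under $x\partial_x$ and
$\nabla^{\tilde h}$. The letters $c$ and $C$ denote positive uniform constants.
A reader interested only in the existence of a lower bound may take $\lambda$
constant.

For a closed oriented hyperbolic surface we will use the collar theorem
\cite[Section~4.1]{Buser}. There are at most $3\gen-3$ simple closed geodesics
$\gamma_a$ of length $\ell_a<1/2$. They have disjoint collars
\begin{equation}\label{collar}
 h=d\rho^2+L^2d\theta^2\,,\qquad L=\ell_a\cosh\rho\le2\,,\qquad
 \theta\in\R/\mathbb Z\,.
\end{equation}
The injectivity radius is comparable to $L$ in these collars and is bounded
from below outside of them, with universal constants.

\subsection{Conformal changes}\label{ss23}

Let $g$ be a smoothly conformally compact metric on a manifold without
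boundary. By Andersson, Chru\'sciel and Friedrich~\cite{ACF}, if
$R_g\to-n(n-1)$ at infinity there is a positive function $u$, tending to one,
such that $\hat g=u^{4/(n-2)}g$ has scalar curvature $-n(n-1)$:
\begin{equation}\label{Yam}
 \tfrac{4(n-1)}{n-2}\Delta_gu=R_gu+n(n-1)u^{\frac{n+2}{n-2}}\,.
\end{equation}
Moreover $u$ has an expansion in powers of $x$ and $\log x$ which can be
differentiated. Suppose that $g-b=O(x^n)$ and $\cR=O(x^{n+1})$. The indicial
roots of the linearised equation are $-1$ and $n$, so comparing coefficients
gives $u=1+u_nx^n+o(x^n)$. Thus $\hat g$ satisfies \eqref{decay}, and
by~\eqref{aspect}
\begin{equation}\label{dm}
 m(\hat g)=m(g)+\tfrac{4(n^2-1)}{n-2}\int_\Sigma u_n\,d\mu_h\,.
\end{equation}

\section{A lower bound on mass}\label{s3}

We call a boundary \emph{mean convex} if its mean curvature is nonnegative, with
the convention that this holds for a Euclidean ball. Minimal boundaries are
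included. We have:

\begin{Theorem}\label{T1}
Let $(M,g)$ be a complete $n$-dimensional manifold with $R_g\ge-n(n-1)$, whose
boundary is either empty or compact and mean convex. If $n\ge4$ assume that $M$
has a finite spin cover. Suppose that $M$ has an end with well defined mass $m$
relative to a static background. Then for every scale function $\lambda$
\begin{equation}\label{main}
 m\ge-C\int_\Sigma\lambda^{-n}\,d\mu_h\,,
\end{equation}
where $C$ is uniform. In particular $m$ is bounded from below by a constant
which depends only upon the background.
\end{Theorem}

\begin{Corollary}\label{C1}
Conjecture~6.1 of~\cite{CDW} holds for $n=3$, and for spin manifolds with
$n\ge4$. That is, the mass of such conformally compact, asymptotically
Birmingham-Kottler manifolds without boundary and with $R\ge-n(n-1)$ is bounded
from below in terms of the conformal class at infinity.
\end{Corollary}

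\begin{Corollary}\label{C2}
In the setting of Theorem~\ref{T1}, let $h$ have constant sectional curvature
$k\in\{0,\pm1\}$. Then
\begin{equation}\label{injb}
 m\ge-C(n)\int_\Sigma\min(1,\inj_h)^{-n}\,d\mu_h\,.
\end{equation}
If $\Sigma$ is a closed oriented hyperbolic surface, then $m\ge-C\,\cE(h)$ with
a universal constant $C$.
\end{Corollary}

\begin{proof}[Proof of Corollaries~\ref{C1} and~\ref{C2}]
The background \eqref{BK} is determined up to isometry by the conformal class,
provided the volume of $h$ is normalised when $k=0$, as in~\cite{CDW}. This
gives Corollary~\ref{C1}.

In constant curvature the function $\iota=\min(1,\inj_h)$ is $1$-Lipschitz.
Smoothing it at the scale $\iota$ gives $\lambda$ with
$\iota/2\le\lambda\le\iota$ and $|\nabla^j\lambda|_h\le C(n,j)\lambda^{1-j}$.
For this choice uniform constants depend only upon $n$, whence \eqref{injb}. On
a hyperbolic surface the collar \eqref{collar} contributes at most
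$C\int_\R L^{-2}d\rho=2C\ell_a^{-2}$ to the integral, and the complement of the
collars at most $C\gen$.
\end{proof}

The rest of this section is the proof of Theorem~\ref{T1}. Passing to a finite
cover multiplies both sides of \eqref{main} by the degree, and does not worsen
uniform constants. Since orientable three-manifolds are spin, we assume from
now on that $M$ is spin.

\subsection{Background spinors}

Let $\bS$ be the complex Clifford algebra with generators $c_1,\dots,c_n$ and
relations $c_ic_j+c_jc_i=2\delta_{ij}$, with the monomials declared orthonormal.
It acts on itself from the left. Each $c_i$ is then Hermitian, and
$G=\mathrm{Spin}(n)$ acts unitarily. We use this reducible module because it is
faithful. Our spinors take values in $E=\bS^N$, with $N$ to be chosen, and
$\ip\cdot\cdot$ is the real part of the Hermitian product. Multilinear maps on
$E$ are measured in operator norm, so that $N$ does not enter the estimates.

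For a spinor field $\Psi$ on a spin manifold put
\begin{gather*}
 p_i=\hat\nabla_i\Psi:=\nabla_i\Psi-\tfrac12c_i\Psi\,,\qquad
 \hat D\Psi:=c_ip_i=(c_i\nabla_i-\tfrac n2)\Psi\,,\qquad U=|\Psi|^2\,,\\
 X_i=\ip{c_i\Psi}\Psi\,,\qquad W_i=\ip{p_i-c_ic_jp_j}\Psi\,,\qquad
 Q(p)=|p|^2-|c_ip_i|^2\,.
\end{gather*}
We have $|X|\le U$. A direct computation, using the Lichnerowicz formula for the
second identity, gives
\begin{equation}\label{Wit}
 \Div X=nU+2\ip{\hat D\Psi}\Psi\,,\qquad \Div W=\tfrac14U\cR+Q(p)\,.
\end{equation}

Let $P$ be the spin frame bundle of $b$ over $\{t\le t_0\}$, for the spin
structure of the end, where $t_0$ is a small uniform constant. Spinor and tensor
fields on the background are equivariant functions on $P$. Cover $\Sigma$ by
$\tilde h$-normal charts $y^A$ of uniform size and uniformly bounded overlap.
In each we take the radially parallel $\tilde h$-orthonormal frame
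$\tilde f_A$. It determines a $b$-orthonormal frame
\[
 f_n=-x\partial_x\,,\qquad f_A=t\big(\tilde f_A+O(t^2)\big)\,,
\]
which is parallel along the $x$-lines. This gives charts $(\log x,y^A,a)$ on
$P$, with $a\in G$. Let $d$ be a Riemannian distance on $P$ which is uniformly
equivalent to the product distance in these charts. For a weight
$\varrho=x^\alpha t^\beta$ we write $T=\cO(\varrho)$ if each derivative of $T$
in these charts, including $T$ itself, is bounded by a uniform multiple of
$\varrho$.

Let $S_\pm$ be the $\pm1$-eigenbundles of Clifford multiplication by $f_n$. We
identify them along the $x$-lines with bundles on $\Sigma$. Let $\cD_A$ be the
spin connection of $h$ in the direction $\tilde f_A$, taken at fixed $x$; it
preserves $S_\pm$. Since $\nabla_{f_A}f_n=f_A+\cO(t^2)$, on the background we
have
\begin{equation}\label{conn}
 \hat\nabla_n=-x\partial_x-\tfrac12c_n\,,\qquad
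 \hat\nabla_A=t\cD_A+\tfrac12c_A(c_n-1)+\dots\,,
\end{equation}
where the dots denote a first order operator with $\cO(t^2)$ coefficients.

The next lemma is proved in Appendix~\ref{A}.

\begin{Lemma}\label{L1}
For some $N$ there is a section $\Psi_0=\cO(1)$ of $S_+^N$ with $|\Psi_0|=1$
such that
\begin{equation}\label{NRc}
 \ip{\Gamma\cD_A\Psi_0}{\Psi_0}=0\qquad\text{for every endomorphism $\Gamma$
 of $\bS$}\,,
\end{equation}
and such that $\Phi=x^{-1/2}\Psi_0:P\to E$ satisfies
\begin{equation}\label{sep}
 |\Phi(q)-\Phi(q')|\ge c\,x(q)^{-1/2}\min\big(1,d(q,q')\big)\,.
\end{equation}
\end{Lemma}

\begin{Lemma}\label{L2}
There is a background spinor $\Psi_b=x^{-1/2}(\Psi_0+\cO(t))$ such that, with
$B_i=\hat\nabla_i\Psi_b$,
\begin{gather}
 B_i=\cO(x^{-1/2}t)\,,\qquad c_iB_i=\cO(x^{-1/2}t^n)\,,\label{B1}\\
 |\Psi_b|^2=x^{-1}\big(1+\cO(t^2)\big)\,,\qquad
 \ip{\Gamma B_i}{\Psi_b}=\cO(x^{-1}t^2)\label{B2}
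\end{gather}
for every fixed endomorphism $\Gamma$ of $\bS$.
\end{Lemma}

\begin{proof}
By \eqref{conn} the operator $x^{1/2}\hat Dx^{-1/2}$ equals $-t\partial_t$ on
$S_+$ and $t\partial_t-n$ on $S_-$, up to an operator
$tc_A\cD_A+\dots$ which maps $\cO(t^j)$ to $\cO(t^{j+1})$. Put
$\Psi_1=(n-1)^{-1}c_A\cD_A\Psi_0$, a section of $S_-^N$. Then $\Psi_0+t\Psi_1$
is mapped to $\cO(t^2)$. An error $\omega=\omega_++\omega_-=\cO(t^j)$ with
$2\le j<n$ is improved to $\cO(t^{j+1})$ by adding
\[
 \int_0^t\omega_+\frac{dt'}{t'}
 +t^n\int_t^{t_0}t'^{-n}\omega_-\frac{dt'}{t'}=\cO(t^j)\,.
\]
After $n-2$ steps we obtain $\Psi_b=x^{-1/2}(\Psi_0+t\Psi_1+\cO(t^2))$
satisfying the second equation in \eqref{B1}. By \eqref{conn},
\[
 B_n=\cO(x^{-1/2}t^2)\,,\qquad
 B_A=x^{-1/2}t\big(\cD_A\Psi_0-c_A\Psi_1+\cO(t)\big)\,.
\]
The remaining claims follow from $\Psi_1\perp\Psi_0$ and from \eqref{NRc}.
\end{proof}

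\subsection{Spinors as coordinates}

We have $\Psi_b-\Phi=\cO(x^{-1/2}t)$, and \eqref{sep} also holds with $q$ and
$q'$ interchanged. Hence $\Psi_b$ satisfies \eqref{sep} once $t_0$ has been
decreased. It is thus an embedding of $P$ in $E$.

This embedding has a tubular neighbourhood of uniform relative size. Indeed,
suppose that $t(q)<\delta$ and $|\Psi-\Psi_b(q)|<\delta x(q)^{-1/2}$, with
$\delta$ small and uniform. By \eqref{sep}, every $q'$ minimising
$|\Psi-\Psi_b(q')|$ lies within distance $C\delta$ of $q$. On a coordinate ball
of that size the function $q'\mapsto x(q)|\Psi-\Psi_b(q')|^2$ is uniformly
convex, by \eqref{sep} and $\Psi_b=\cO(x^{-1/2})$. So the minimiser $q(\Psi)$ is
unique, and is the only critical point in the ball. By the implicit function
theorem it is smooth in $\Psi$, with $j$-th derivatives bounded by $C_jx^{j/2}$.

We therefore have a $G$-invariant open set
\[
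 \cT=\big\{\Psi_b(q)+\xi\;:\;t(q)<\delta\,,\ \ \xi\perp d\Psi_b(T_qP)\,,\ \
 s:=x(q)^{1/2}|\xi|<\delta\big\}\subset E\,,
\]
on which $q$ and $\xi$ are smooth equivariant functions of $\Psi$. Decreasing
$\delta$ does not affect the bounds. \emph{From now on every function on $P$,
such as $x$, $t$, $V$, $\Psi_b$ or $B$, is viewed as a function on $\cT$ by
composition with $q(\Psi)$.} For functions on $\cT$ the notation
$T=\cO(\varrho)$ means $|\partial_\Psi^jT|\le C_jx^{j/2}\varrho$. This is
consistent with the earlier one. Both $\Psi$ and $\xi$ are $\cO(x^{-1/2})$, and
$U$ is comparable to $x^{-1}$ on $\cT$.

Let now $\Psi$ be a spinor field on an arbitrary $n$-dimensional Riemannian spin
manifold. Every equivariant map $T$ from $\cT$ to a representation of $G$
defines a field $T(\Psi)$ on the open set where $\Psi\in\cT$, and
\begin{equation}\label{chain}
 \nabla_iT=dT\big(p_i+\tfrac12c_i\Psi\big)\,.
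\end{equation}
Denote by $\cP_j(\varrho)$ the polynomials of degree at most $j$ in $x^{1/2}p$
whose coefficients are $\cO(\varrho)$ functions on $\cT$. By \eqref{chain},
\[
 T=\cO(\varrho)\quad\Longrightarrow\quad\nabla T\in\cP_1(\varrho)\,.
\]
Also $W\in\cP_1(x^{-1})$ and $Q\in\cP_2(x^{-1})$. These are functions of
$(\Psi,p)\in\cT\times E^n$ which make no reference to the manifold. We call
$(\Psi_b(q),B(q))$ a \emph{model point}, and for general $(\Psi,p)$ we write
\[
 w=p-B(q(\Psi))\,.
\]
At $\Psi_b(q)$ the space $E$ is spanned by three kinds of vectors: those
\emph{normal} to $\Psi_b(P)$, the \emph{vertical} ones $\Omega\Psi_b$ with
$\Omega\in\mathfrak{so}(n)$, and the \emph{horizontal} ones $\nabla_j\Psi_b$.

\subsection{A corrected Witten current}

Set $\phi=V/|\Psi_b|^2=1+\cO(t^2)$. We may assume that $1/2\le\phi\le2$.

\begin{Proposition}\label{P1}
There exist an equivariant vector $Z(\Psi,p)$ and an invariant function
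$\cL(\Psi,p)$, with
\begin{equation}\label{ZL}
 Z-W\in\cP_1(x^{-1}t)\,,\qquad \cL-Q\in\cP_2(x^{-1}t)\,,
\end{equation}
such that for every metric and every spinor field with values in $\cT$
\begin{equation}\label{divZ}
 \Div Z=\tfrac14\phi U\cR+\cL\,.
\end{equation}
Moreover $Z$, $\cL$ and the full differential of $\cL$ vanish at the model
points.
\end{Proposition}

\begin{proof}
Let $\mathring W_i=\ip{B_i-c_ic_jB_j}{\Psi_b}$. This is $\cO(x^{-1}t^2)$ by
\eqref{B2}. It follows from \eqref{Wit} that $Z_0=\phi(W-\mathring W)$ satisfies
\eqref{divZ} with $\cL$ replaced by
\[
 \cL_0=\phi Q+W_i\nabla_i\phi-\Div(\phi\mathring W)\in Q+\cP_2(x^{-1}t^2)\,.
\]
Let $\alpha_i(q)\in E$ be the gradient of $\cL_0$ with respect to $p_i$ at the
model point. Then $\alpha_i=2(B_i-c_ic_jB_j)+\cO(x^{-1/2}t^2)$, and
Lemma~\ref{L2} gives
\begin{equation}\label{alpha}
 \alpha_i=\cO(x^{-1/2}t)\,,\qquad
 \ip{\alpha_i}{\Omega\Psi_b}=\cO(x^{-1}t^2)\quad
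 \text{for }\Omega\in\mathfrak{so}(n)\,.
\end{equation}
We will remove the normal and the vertical components of $\alpha_i$ by
subtracting two divergences.

For the normal ones, let
\[
 Y_i=\ip{\alpha_i}{\xi}=\cO(x^{-1}t)\,.
\]
Where $\xi=0$, the differential $d\xi$ is the normal projection. So at a model
point the $p_i$-gradient of $\Div Y$ is the normal part of $\alpha_i$.

For the vertical ones, recall that the map
$(\Omega_i)\mapsto(\Omega_i)_{kj}-(\Omega_j)_{ki}$ is an isomorphism from
$\R^n\otimes\mathfrak{so}(n)$ to $\Lambda^2\R^n\otimes\R^n$, as in the
construction of the Levi-Civita connection. Hence there is a unique background
tensor $\beta_{ijk}=-\beta_{jik}$ such that
\[
 \beta_{ijk}(\Omega_i)_{kj}=\ip{\alpha_i}{\Omega_i\Psi_b}
 \qquad\text{for all }\Omega_1,\dots,\Omega_n\in\mathfrak{so}(n)\,.
\]
By \eqref{alpha} we have $\beta=\cO(x^{-1}t^2)$. Let $(u^\mu)=(\log x,y^A)$, and
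let $\theta_{\mu k}=\cO(t^{-1})$ be the orthonormal frame components of the
background vector field $\partial/\partial u^\mu$. Define
\[
 Y'_i=\beta_{ijk}\big(\theta_{\mu k}\nabla_ju^\mu-\delta_{jk}\big)
 \in\cP_1(x^{-1}t)\,.
\]
This does not depend upon the chart, and the bracket vanishes at model points.
The Hessian of $u^\mu$ is symmetric, so that
\begin{equation}\label{divY}
 \Div Y'=(\nabla_i\beta_{ijk})\big(\theta_{\mu k}\nabla_ju^\mu-\delta_{jk}\big)
 +\beta_{ijk}\nabla_i\theta_{\mu k}\nabla_ju^\mu\in\cP_2(x^{-1}t)\,.
\end{equation}
Consider \eqref{divY} at a model point. Adding normal vectors to the $p_i$
changes nothing, because $dq$ annihilates them. Adding $\Omega_i\Psi_b$ to $p_i$
leaves $\nabla_ju^\mu$ unchanged and, by equivariance, adds
$(\Omega_i)_{kl}\theta_{\mu l}$ to $\nabla_i\theta_{\mu k}$. It therefore adds
$\beta_{ijk}(\Omega_i)_{kj}=\ip{\alpha_i}{\Omega_i\Psi_b}$ to $\Div Y'$.

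We set
\[
 Z=Z_0-Y-Y'\,,\qquad \cL=\cL_0-\Div Y-\Div Y'\,.
\]
Then \eqref{ZL} and \eqref{divZ} hold. At model points $Z=0$, and
$\partial\cL/\partial p_i$ is orthogonal to the normal and to the vertical
vectors. Applying \eqref{divZ} to $(b,\Psi_b)$ shows that $\cL=0$ there.

The remaining derivatives vanish because the background is static. Let
$(g_\epsilon,\Psi_\epsilon)$ be a variation of $(b,\Psi_b)$ with compact support
in $\{t<\delta\}$. Then $Z$ has compact support, and \eqref{divZ} together with
\eqref{lin} gives
\begin{equation}\label{stat}
 \frac d{d\epsilon}\Big|_{\epsilon=0}\int\cL\,d\mu_{g_\epsilon}
 =-\frac14\int V\dot R\,d\mu_b=0\,.
\end{equation}
Given a compactly supported field of endomorphisms $K$, not necessarily
symmetric, declare the frame $f_i+\epsilon K_{ij}f_j$ to be orthonormal, and
keep the components of the spinor fixed. The change of the spin connection acts
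through $\mathfrak{so}(n)$, so the variation of $p_i$ is
$K_{ij}\nabla_j\Psi_b$ plus a vertical vector. The variation of the measure does
not contribute, as $\cL=0$. Thus
\[
 \int K_{ij}\ip{\partial\cL/\partial p_i}{\nabla_j\Psi_b}\,d\mu_b=0
 \qquad\text{for all }K\,.
\]
So $\partial\cL/\partial p_i$ is orthogonal to the horizontal vectors as well,
and vanishes. Finally, varying only the spinor in \eqref{stat} gives
$\partial\cL/\partial\Psi=0$.
\end{proof}

\begin{Corollary}\label{C4}
If $\Psi\in\cT$ and $c_ip_i=0$, then
\begin{equation}\label{Lbound}
 \cL\ge|w|^2-Ct\big(|w|^2+|\xi|^2\big)-Cx^{-1}t^{2n}\,.
\end{equation}
\end{Corollary}

\begin{proof}
Expand $\cL$ along the segment from the model point $(\Psi_b,B)$ to
$(\Psi_b+\xi,B+w)$, on which $q$ is constant. By Proposition~\ref{P1} only the
second order remainder is present. The remainder of $Q$ is
$Q(w)=|w|^2-|c_iB_i|^2$, to which \eqref{B1} applies. For $\cL'=\cL-Q$ we have,
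by~\eqref{ZL},
\[
 |\partial_p^2\cL'|\le Ct\,,\qquad
 |\partial_p\partial_\Psi\cL'|\le Ct(1+x^{1/2}|p|)\,,\qquad
 |\partial_\Psi^2\cL'|\le Ct(1+x|p|^2)\,.
\]
As $x^{1/2}|B|$ and $x^{1/2}|\xi|$ are bounded, the remainder of $\cL'$ is at
most $Ct(|w|^2+|\xi|^2)$ in absolute value.
\end{proof}

\subsection{A global inequality}

We still have to absorb the negative terms in \eqref{Lbound}, and to pass from
$Z$ to $W$ as $\Psi$ leaves $\cT$. A multiple of $X$ does both. Let
$\tau\in(0,1]$ be a parameter, and define on $\cT$
\[
 z=\frac t\tau\,,\qquad \eta=\frac{z^n}{1+z^{1/2}}\,,\qquad
 \sigma=s^2+\eta\,,\qquad \cG=s^2+z^{n+1/2}\,.
\]
Until $\tau$ is chosen, all constants are independent of it.

\begin{Lemma}\label{L3}
If $\delta$ is small enough, then on $\cT\cap\{z<\delta\}$
\begin{equation}\label{grad}
 |\nabla\sigma|\le n\sigma-\tfrac1{16}\cG+Cx|w|^2\,.
\end{equation}
\end{Lemma}

\begin{proof}
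Write $\varpi=x^{1/2}|w|$. We have
\[
 \nabla_i\Psi=\big(B_i+\tfrac12c_i\Psi_b\big)+w_i+\tfrac12c_i\xi\,,
\]
and the first term is tangent to $\Psi_b(P)$. The gradient in $E$ of the squared
distance $|\xi|^2$ is $2\xi$. Hence
$\nabla_i|\xi|^2=2\ip\xi{w_i}+\ip{c_i\xi}\xi$, and
\[
 x\,\big|\nabla|\xi|^2\big|\le s^2+2s\varpi\,.
\]
On the background $|d\log x|_b=1$ and $|d\log t|_b\le1+Ct$. Comparing
\eqref{chain} with its value at the model point we find
\[
 |\nabla\log x|\le1+C(s+\varpi)\,,\qquad |\nabla\log z|\le1+C(z+s+\varpi)\,.
\]
For $z\le1$ we have $0\le z\,d\eta/dz\le n\eta-\frac18z^{n+1/2}$. Therefore
\[
 |\nabla s^2|\le(2+C\delta)s^2+Cs\varpi\,,\qquad
 |\nabla\eta|\le n\eta-\tfrac18z^{n+1/2}+Cz^n(z+s+\varpi)\,.
\]
Now $z^{n+1}\le\delta^{1/2}\cG$ and $z^n\le\delta^{1/2}\cG^{1/2}$. Since
$n-2\ge1$, the sum of the two estimates is at most
$n\sigma-\frac18\cG+C\delta^{1/2}\cG+C\cG^{1/2}\varpi$, and \eqref{grad}
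follows.
\end{proof}

We fix $\delta$, and then $\sigma_0>0$ so small that $\sigma\le4\sigma_0$ implies
$s,z\le\delta/2$. The set $\{\sigma\le4\sigma_0\}\subset\cT$ is closed in $E$,
since $\Sigma$ is compact and $|\Psi|\to\infty$ as $x\to0$. Choose smooth
functions $\zeta$ and $\chi$ of $\sigma$ as follows:
\begin{itemize}
\item $\zeta$ is concave and nondecreasing, with $\zeta=\sigma$ for
 $\sigma\le\sigma_0/2$ and $\zeta=\sigma_0$ for $\sigma\ge2\sigma_0$;
\item $0\le\chi\le1$, with $\chi=1$ for $\sigma\le3\sigma_0$ and $\chi=0$ for
 $\sigma\ge4\sigma_0$.
\end{itemize}
They extend to smooth invariant functions on $E$, equal to $\sigma_0$ and to $0$
outside of $\cT$. Note that $\chi=\cO(1)$ independently of $\tau$, because
$\log z-\log t$ is constant. For any spinor field, the vector field
\begin{equation}\label{J}
 J=W+\chi(Z-W)+\varepsilon\zeta X
\end{equation}
is smooth on the whole manifold.

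\begin{Proposition}\label{P2}
There are uniform constants $\varepsilon,\tau>0$ such that every solution of
$\hat D\Psi=0$, on any $n$-dimensional Riemannian spin manifold, satisfies
\begin{equation}\label{divJ}
 \Div J\ge\tfrac14\big(1+\chi(\phi-1)\big)U\cR\,.
\end{equation}
\end{Proposition}

\begin{proof}
Let $I$ be the left-hand side of \eqref{divJ} minus the right-hand side. On the
support of $\chi$ we have $t\le\tau$.

Suppose first that $\Psi\in\cT$ and $\sigma<3\sigma_0$. Then
$I=\cL+\varepsilon\Div(\zeta X)$. By \eqref{Wit}, $|X|\le U$ and Lemma~\ref{L3},
\[
 \Div(\zeta X)\ge U\big(n\zeta-\zeta'|\nabla\sigma|\big)
 \ge U\big(n(\zeta-\sigma\zeta')+\tfrac1{16}\zeta'\cG\big)-C|w|^2\,.
\]
The quantity
$\zeta-\sigma\zeta'=\int_0^\sigma(\zeta'(\sigma')-\zeta'(\sigma))\,d\sigma'$ is
nonnegative, and is at least $\sigma_0/4$ where $\zeta'\le1/2$. Since
$\cG\le2\sigma\le6\sigma_0$, we obtain $\Div(\zeta X)\ge cU\cG-C|w|^2$. On the
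other hand \eqref{Lbound} gives $\cL\ge(1-C\tau)|w|^2-C\tau U\cG$. Thus
\begin{equation}\label{I1}
 I\ge(1-C\tau-C\varepsilon)|w|^2+(c\varepsilon-C\tau)U\cG\,.
\end{equation}

Suppose next that $\Psi$ lies outside of the closed set $\{\sigma\le2\sigma_0\}$.
Then $\zeta$ is constant nearby, and
\[
 I=|p|^2+n\varepsilon\sigma_0U+\chi(\cL-Q)+(Z_i-W_i)\nabla_i\chi\,.
\]
The last two terms vanish off the support of $\chi$, and belong to
$\cP_2(x^{-1}t)$ by \eqref{ZL}. So
\begin{equation}\label{I2}
 I\ge(1-C\tau)|p|^2+(n\varepsilon\sigma_0-C\tau)U\,.
\end{equation}
Choosing first $\varepsilon$ and then $\tau$ small makes the right-hand sides of
\eqref{I1} and \eqref{I2} nonnegative.
\end{proof}

\subsection{The flux at infinity}

\begin{proof}[Proof of Theorem~\ref{T1}]
We start with $\partial M=\emptyset$. For later use we allow the negative part
$\cR_-$ of $\cR$ to be nonzero on a compact set. In this proof $x$ and $t$ again
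denote the coordinates on the end, and $\Psi_b$ the field of Lemma~\ref{L2}.

On the end we identify the spin frames of $g$ and of $b$ through the positive
symmetric map which sends $b$-orthonormal frames to $g$-orthonormal ones. Let
$\Psi_*$ be $\Psi_b$ multiplied by a cut-off function which is supported in the
end and equals one near $x=0$. By \eqref{B1},
$\hat D\Psi_*=O\big(x^{-1/2}(\|e\|_1+x^n)\big)$, which is in $L^2$
by~\eqref{decay}. On a complete manifold $c_i\nabla_i$ is essentially
skew-adjoint \cite[Theorem~II.5.7]{LM}, so $\hat D$ is invertible on $L^2$. We
obtain a smooth solution
\begin{equation}\label{sol}
 \Psi=\Psi_*+\psi\,,\qquad\hat D\Psi=0\,,\qquad
 \|\psi\|_{L^2}\le\tfrac2n\|\hat D\Psi_*\|_{L^2}\,.
\end{equation}
As $R_g$ is bounded from below, the Lichnerowicz formula gives
$\nabla\psi\in L^2$. On unit balls far out in the end, interior estimates bound
$\sup|\psi|$ in terms of $\|\psi\|_{L^2}$ and of the local supremum of
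$|\hat D\Psi_*|$. Hence $x^{1/2}|\psi|\to0$. It follows that near $x=0$ we have
$\Psi\in\cT$ and $|\xi|\le|\psi|$, that $x(q(\Psi))/x$ and $t(q(\Psi))/t$ tend
to one, and that $\sigma\to0$. In particular
\[
 J=Z+\varepsilon\sigma X\qquad\text{near }x=0\,.
\]

Let $\chi_*$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,0]$
and to $0$ on $[1,\infty)$. For large $j$ put $\chi_j=\chi_*(-\log x-j)$ on the
end and $\chi_j=1$ elsewhere, and let
\[
 \cF_j(J)=-\int_Md\chi_j(J)\,d\mu_g\,.
\]
Since $|J|\le C(|\Psi|^2+|\Psi||\nabla\Psi|)$, the field $J$ is integrable on the
support of $\chi_j$. We can thus integrate \eqref{divJ} against $\chi_j$, using
cut-offs with small gradient on any other ends, to obtain
\begin{equation}\label{flux}
 \cF_j(J)\ge-\frac12\int_MU\cR_-\,d\mu_g\,.
\end{equation}

Vector fields which are integrable on the end contribute $o(1)$ to $\cF_j$ as
$j\to\infty$. This applies to $s^2X$, which is bounded by $C|\psi|^2$. Further
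$|\eta X|\le(1+o(1))\tau^{-n}\lambda^{-n}x^{n-1}$. Hence
\begin{equation}\label{fluxX}
 \limsup_{j\to\infty}\cF_j(\sigma X)\le\tau^{-n}\int_\Sigma\lambda^{-n}d\mu_h\,.
\end{equation}

It remains to identify the flux of $Z$. Let $\dot Z(e,\psi)$ be the derivative
at $\epsilon=0$ of the vector field $Z$ associated with
$(b+\epsilon e,\Psi_b+\epsilon\psi)$. It is a linear first order differential
operator in $(e,\psi)$. Since $Z\in\cP_1(x^{-1})$ vanishes at model points, near
$x=0$ we have
\begin{gather*}
 |\dot Z|\le C\big(x^{-1}\|e\|_1+x^{-1/2}(|\psi|+|\nabla\psi|)\big)\,,\\
 |Z-\dot Z|\le C\big(x^{-1}\|e\|_1^2+|\psi|^2+|\nabla\psi|^2\big)\,.
\end{gather*}
So $Z-\dot Z$ and $|e|\dot Z$ are integrable, and
$\cF_j(Z)=-\int d\chi_j(\dot Z)\,d\mu_b+o(1)$. Now linearise \eqref{divZ}. The
differential of $\cL$ vanishes at model points, so \eqref{lin} gives
\[
 \Div_b\big(\dot Z(e,\psi)-\tfrac14\bU(e)\big)=0
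 \qquad\text{for \emph{all} fields }(e,\psi)\,.
\]
Apply this to our pair $(e,\psi)$ multiplied by a cut-off function which is
supported in $\{t<\delta\}$ and equals one near $x=0$. We find that
$\dot Z-\frac14\bU$ has zero flux through every level set of $x$ close to
infinity. Therefore $\cF_j(Z)\to m/4$. With \eqref{flux} and \eqref{fluxX} this
yields
\begin{equation}\label{final}
 m\ge-4\varepsilon\tau^{-n}\int_\Sigma\lambda^{-n}d\mu_h
 -2\int_MU\cR_-\,d\mu_g\,,
\end{equation}
which proves the theorem when $\partial M=\emptyset$.

Finally let $\partial M$ be compact and mean convex. Fix a compact neighbourhood
of $\partial M$ which is disjoint from the end. By the deformation theorem of
B\"ar and Hanke \cite[Section~3]{BaH}, for every $\kappa>0$ the metric can be
changed within this neighbourhood so that the strict inequality $\cR>-\kappa$
persists and the double of $M$ carries a smooth metric. We apply \eqref{final}
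to the double, with $\Psi_*$ supported in the original end. By \eqref{sol} the
last integral is at most $\kappa\|\hat D\Psi_*\|^2_{L^2}$, and this norm does not
depend upon $\kappa$. Letting $\kappa\to0$ ends the proof.
\end{proof}

\section{Solutions with negative mass}\label{s4}

\subsection{Arbitrary topology and conformal class}

When $\Ric_h=-(n-2)h$, the mass of the extremal Birmingham-Kottler metric is
\[
 m_{\mathrm{crit}}(h)
 =-\frac{2(n-1)}n\Big(\frac{n-2}n\Big)^{\frac{n-2}2}|\Sigma|_h<0\,.
\]
For a surface of genus $\gen$ this equals $-16\pi(\gen-1)/(3\sqrt3)$.

\begin{Theorem}\label{T2}
Let $\bar M$ be a compact connected manifold of dimension $n\ge3$ with boundary
$\Sigma$, and let $\Ric_h=-(n-2)h$. For every $m_*>m_{\mathrm{crit}}(h)$ the
interior of $\bar M$ carries a conformally compact metric with scalar curvature
$-n(n-1)$, conformal infinity $[h]$, and mass at most $m_*$.
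\end{Theorem}

\begin{proof}
Define $m_c$ by $m_*=2(n-1)m_c|\Sigma|_h$. By \eqref{aspect} the metric
\[
 \frac{dr^2}{r^2-1-2m_cr^{2-n}}+r^2h
\]
has mass $m_*$. The condition on $m_*$ says that
$2m_c>\min_{r>0}(r^n-r^{n-2})$, so the denominator has a largest positive zero,
which is simple. Doubling there gives a metric $d\rho^2+r(\rho)^2h$ on
$\R\times\Sigma$. The scalar curvature of any metric of this form is
\begin{equation}\label{warp}
 -(n-1)(n-2)\frac{1+r'^2}{r^2}-2(n-1)\frac{r''}r\,,
\end{equation}
which here equals $-n(n-1)$.

We keep the end $\rho\to-\infty$ and close off the other one. For $\rho\ge\rho_1$
large we have $r'>0$ and $r''>0$. Let $\varsigma$ be smooth, concave and
nondecreasing, with $\varsigma(\rho)=\rho$ for $\rho\le\rho_1$, and constant for
$\rho\ge\rho_1+1$. For $\rho\ge\rho_1$ the function $\tilde r=r\circ\varsigma$
satisfies $0\le\tilde r'\le r'\circ\varsigma$ and
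$\tilde r''\le r''\circ\varsigma$. By \eqref{warp} the metric
$d\rho^2+\tilde r^2h$ has $R\ge-n(n-1)$. It ends in a cylinder $d\rho^2+r_1^2h$,
where $r_1\to\infty$ as $\rho_1\to\infty$.

Fix a metric $g_0$ on $\bar M$ which near the boundary is the product of an
interval with $h$, and attach $(\bar M,r_1^2g_0)$ to the cylinder. For $r_1$
large the resulting metric $g$ has $R_g\ge-n(n-1)$ everywhere, and it lives on
the interior of $\bar M$. By the maximum principle the solution of \eqref{Yam}
satisfies $u\le1$. Thus $u_n\le0$, and $m(\hat g)\le m_*$ by \eqref{dm}.
\end{proof}

\subsection{Short geodesics}

Let now $(\Sigma,h)$ be a closed oriented hyperbolic surface of genus $\gen$,
with short geodesics $\gamma_a$ as in Section~\ref{ss22}. In the remainder of
this section all constants are universal.

\begin{Theorem}\label{T3}
The interior of a handlebody with boundary $\Sigma$ carries a conformally compact
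metric with scalar curvature $-6$, conformal infinity $[h]$, and mass
\begin{equation}\label{upper}
 m\le-\frac{128\pi^3}{27}\sum_a\ell_a^{-2}+C\Big(\gen+\sum_a\ell_a^{-1}\Big)\,.
\end{equation}
\end{Theorem}

\begin{Corollary}\label{C3}
The inequalities \eqref{twosided} hold. They remain true if the infimum is taken
over metrics with $R=-6$ on handlebodies, or over all three-dimensional
manifolds as in Theorem~\ref{T1} with an end asymptotic to \eqref{BK}.
\end{Corollary}

\begin{proof}[Proof of Corollary~\ref{C3}]
The lower bound is Corollary~\ref{C2}. Put $S=\sum_a\ell_a^{-2}$. There are fewer
than $3\gen$ terms in this sum, so \eqref{upper} implies $m\le-S+C_1\gen$. If
$S\ge2C_1\gen$, this is at most $-S/2\le-c\,\cE(h)$. Otherwise $\cE(h)$ is
comparable to $\gen$, and we apply Theorem~\ref{T2} to a handlebody with
$m_*=m_{\mathrm{crit}}(h)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
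We fill each collar with a Horowitz-Myers metric whose scale follows the
circumference $L$, and then estimate the cost of restoring constant scalar
curvature.

\emph{The approximate solution.} Fix a smooth nondecreasing function $\Lambda$
with $\Lambda(L)=L$ for $L\le1$ and $\Lambda=3/2$ near $L=2$. Let
$\lambda=\frac3{4\pi}\Lambda(L)$ on the collars \eqref{collar}, extended by a
constant to $\Sigma$. For this scale function uniform constants are universal.
On the part $\mathcal C_a=\{L\le1\}$ of a collar we have
\[
 \tilde h=dy^2+d\varphi^2\,,\qquad dy=d\rho/\lambda\,,\qquad
 \varphi\in\R\big/\tfrac{4\pi}3\mathbb Z\,,\qquad |y|\le y_a\,,
\]
where $8\le y_a\le C/\ell_a$. There $\partial_y\log\lambda=\lambda\tanh\rho$, so
all derivatives of $\log\lambda$ of positive order are $O(\lambda)$. In
particular $\lambda\ge c$ outside of the sets $\{|y|<y_a-4\}$. Note also that
\begin{equation}\label{area}
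 |\Sigma|_{\tilde h}\le C\Big(\gen+\sum_a\ell_a^{-1}\Big)\,.
\end{equation}

We use $t=x/\lambda$ as a coordinate and put $b_0=t^{-2}(dt^2+\tilde h)$. The
background \eqref{BK} reads
\begin{equation}\label{bt}
 b=\Big(\frac{dt}t+d\log\lambda\Big)^2
 +t^{-2}\Big(1+\frac{x^2}4\Big)^2\tilde h\,,\qquad
 V=\frac1x\Big(1-\frac{x^2}4\Big)\,.
\end{equation}
Over $\mathcal C_a$ the metric $b_0$ is hyperbolic, and we also have the
Horowitz-Myers metric and its static potential,
\begin{gather*}
 g_\HM=t^{-2}\Big[dt^2+\big(1+\tfrac{t^3}4\big)^{4/3}dy^2
 +\big(1+\tfrac{t^3}4\big)^{-2/3}\big(1-\tfrac{t^3}4\big)^2d\varphi^2\Big]\,,\\
 V_\HM=t^{-1}\big(1+\tfrac{t^3}4\big)^{2/3}\,.
\end{gather*}
They satisfy $R=-6$ and $\Delta V_\HM=3V_\HM$. The period of $\varphi$ is the one
for which both are smooth across the axis $t^3=4$.

Choose cut-off functions with values in $[0,1]$ and bounded derivatives as
follows. The function $\chi(t)$ equals $1$ for $t\le1/4$ and $0$ for $t\ge1/2$.
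For $i=1,2$ the function $\omega_i$ on $\Sigma$ equals $1$ on the sets
$\{|y|\le y_a-2i\}$, and vanishes outside of the sets $\{|y|\le y_a-2i+1\}$. On
$\{t<1\}$ define
\begin{gather*}
 g=b_0+\chi\,(b-b_0)+\omega_1\,(g_\HM-b_0)\,,\\
 \tilde V=\frac1x\Big(1-\frac{x^2}4\Big)^{\chi}
 \Big(1+\frac{t^3}4\Big)^{2\omega_1/3}\,,\qquad
 \hat V=\big(1-(1-\chi)(1-\omega_2)\big)\tilde V\,.
\end{gather*}
Since $g_\HM-b_0\ge-\frac35t^{-2}\tilde h$ for $t\le1$, the tensor $g$ is a
metric uniformly equivalent to $b_0$. Where $t\ge1/2$ and $|y|<y_a-2$ we have
$g=g_\HM$ and $\tilde V=V_\HM/\lambda$. Over these sets we continue $g$,
$\tilde V$ and $\hat V$ up to the axis, which attaches a two-handle along each
$\gamma_a$.

Filling in the remaining boundary components by handlebodies yields a handlebody
with boundary $\Sigma$; let $M$ be its interior. We keep $g$ on
$\{t\le3/4\}$ and on the solid cylinders $\{|y|\le y_a-5/2\}$, and extend it
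\emph{arbitrarily} to a smooth metric on $M$. We extend $\hat V$ by zero.

Near infinity $g-b=\omega_1(g_\HM-b_0)$ is tangential, with trace
$-\frac13\omega_1t^3+O(t^4)$. By \eqref{aspect},
\begin{equation}\label{mg}
 m(g)=-\int_\Sigma\omega_1\lambda^{-3}d\mu_h
 =-\Big(\frac{4\pi}3\Big)^3\sum_a\int\omega_1\frac{d\rho}{L^2}
 \le-\frac{128\pi^3}{27}\sum_a\ell_a^{-2}+C\gen\,.
\end{equation}
Here we used $\int_\R L^{-2}d\rho=2\ell_a^{-2}$, and the fact that $L\ge c$
wherever $\omega_1\ne1$.

\emph{The error.} We claim that on the support of $\hat V$
\begin{equation}\label{err}
 |R_g+6|+\tilde V^{-1}\big|\Delta_g\hat V-3\hat V\big|\le C\lambda t^4\,.
\end{equation}
For a metric $g$ and a one-form $\vartheta$ let
$\cN(g,\vartheta)=(R_g+6,\ \Div_g\vartheta+|\vartheta|_g^2-3)$. Where
$\hat V=\tilde V$, the claim is a bound on $\cN(g,d\log\tilde V)$.

Consider first $t\ge1/4$. Over $\{|y|<y_a-4\}$ the pair $(g,d\log\tilde V)$ is
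$O(\lambda)$-close in $C^2$ to $(g_\HM,d\log V_\HM)$, where $\cN$ vanishes.
Elsewhere $\lambda\ge c$, and the left-hand side of \eqref{err} is bounded.

Consider next $t\le1/4$. Off the support of $\omega_1$ we have
$(g,\hat V)=(b,V)$. Over $\mathcal C_a$ write
$(g,d\log\tilde V)=\mathsf p_0+\mathsf p_1+\mathsf p_2$, where
\[
 \mathsf p_0=(b_0,-d\log t)\,,\qquad \mathsf p_0+\mathsf p_1=(b,d\log V)\,.
\]
In the $b_0$-norm, and with two derivatives, $\mathsf p_1=O(\lambda t)$ by
\eqref{bt} and $\mathsf p_2=O(t^3)$. The operator $\cN$ vanishes at
$\mathsf p_0$ and at $\mathsf p_0+\mathsf p_1$, so
\[
 \cN(\mathsf p_0+\mathsf p_1+\mathsf p_2)
 =\cN(\mathsf p_0+\mathsf p_2)+O(\lambda t^4)\,.
\]
Where $\omega_1\equiv1$ the first term on the right is zero. Elsewhere
$\lambda\ge c$ and that term is $O(t^4)$. Indeed, it would be $O(t^6)$ for
constant $\omega_1$, as it vanishes for $\omega_1=0$ and $\omega_1=1$, while
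derivatives of $\omega_1$ are $O(t)$ in the $b_0$-norm. This proves \eqref{err}.

\emph{The conformal correction.} By \eqref{err} the results of
Section~\ref{ss23} apply. Let $u=1+v$ solve \eqref{Yam}, so that
\begin{equation}\label{u3}
 8\Delta_gv=(R_g+6)u+6(u^5-u)\ge(R_g+6)u+24v\,.
\end{equation}
Every point of the support of $\hat V$ is the centre of a ball of universal
radius $d_0$ on which $g$ has universally bounded geometry. There
$8\Delta_gu\ge6u^5-Cu$. If $d$ denotes the distance to the centre, the function
$C'(d_0^2-d^2)^{-1/2}$ is a supersolution for large $C'$, and it blows up at the
boundary of the ball. The maximum principle gives $u\le C$ on the support of
$\hat V$, whichever extension of $g$ was chosen.

By \eqref{dm}, Green's formula, \eqref{u3} and $\hat V\ge0$,
\begin{align*}
 m(u^4g)-m(g)&=32\int_\Sigma u_3\,d\mu_h
 =8\int_M\big(v\Delta_g\hat V-\hat V\Delta_gv\big)d\mu_g\\
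 &\le\int_M\Big(8v\big(\Delta_g\hat V-3\hat V\big)-\hat V(R_g+6)u\Big)d\mu_g\,.
\end{align*}
On the support of $\hat V$ we have $\tilde V\le C/(\lambda t)$ and
$d\mu_g\le Ct^{-3}dt\,d\mu_{\tilde h}$. By \eqref{err} the last integral is
therefore at most $C|\Sigma|_{\tilde h}$. Together with \eqref{area} and
\eqref{mg} this gives \eqref{upper}.
\end{proof}

\section{An optimal bound?}\label{s5}

Conjecture~6.1 of~\cite{CDW} remains open for manifolds of dimension $n\ge4$
without a finite spin cover. The constant in Theorem~\ref{T1} is not sharp, and
our argument does not decide whether the infimum of the mass is attained.

In dimension three, Theorem~\ref{T3} shows that $m_{\inf}(h)$ lies strictly below
$m_{\mathrm{crit}}(h)$ as soon as $h$ has a sufficiently short geodesic. The
coefficient in \eqref{upper} comes from integrating, along the collars, the
Horowitz-Myers energy density, which is optimal on tori by~\cite{BH}. It is
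natural to ask whether
\[
 m_{\inf}(h)\Big/\sum_a\ell_a^{-2}\longrightarrow-\frac{128\pi^3}{27}
\]
when the systole of $h$ tends to zero at fixed genus.

\appendix
\section{The boundary spinors}\label{A}

Here we prove Lemma~\ref{L1}. The first step is the construction of~\cite{NR},
which we repeat in order to obtain uniform bounds.

Let $r$ be the rank of $S_+$. For a tuple $\Xi=(\psi_l)$ of sections of $S_+$
write $\Xi\Xi^*=\sum_l\psi_l\psi_l^*$ and
$(\cD\Xi)\Xi^*=\sum_l(\cD\psi_l)\psi_l^*$. We look for $\Xi$ with
\begin{equation}\label{Xi}
 \Xi\Xi^*=r^{-1}\mathrm{Id}\,,\qquad(\cD\Xi)\Xi^*=0\,.
\end{equation}
In one of our charts $\cD=d+\mathsf A$, where $\mathsf A=\cO(1)$ is
anti-Hermitian. Fix a finite union $\{v_l\}$ of orthonormal bases of
$\mathbb C^r$ such that the matrices $v_lv_l^*$ span the Hermitian ones. For a
constant $K$ and real functions $\mu_{lA}$ with $|\mu_{lA}|\le1/2$, consider the
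tuple
\[
 \psi_{lA\pm}=(1\pm\mu_{lA})^{1/2}e^{\pm iKy^A}v_l\,.
\]
Summing over all indices we find, with a constant $\kappa_0=\kappa_0(n)>0$,
\[
 \sum\psi\psi^*=\kappa_0\,\mathrm{Id}\,,\qquad
 \sum(\cD\psi)\psi^*=2iK\sum_{l,A}\mu_{lA}\,v_lv_l^*\,dy^A+\kappa_0\mathsf A\,.
\]
The second expression vanishes when the $\mu_{lA}$ are suitable fixed linear
functions of $\mathsf A/K$, and $|\mu_{lA}|\le1/2$ holds for a large uniform $K$.
After normalisation this solves \eqref{Xi} in the chart. Call $\Xi_\alpha$ the
solution in the $\alpha$-th chart. Choose nonnegative functions
$\rho_\alpha=\cO(1)$, supported in the charts, with $\sum\rho_\alpha^2=1$. Since
$\sum\rho_\alpha d\rho_\alpha=0$, the tuple $\Xi=(\rho_\alpha\Xi_\alpha)_\alpha$
solves \eqref{Xi} on $\Sigma$. In particular $|\Xi|=1$.

We may assume that $|y^A_\alpha|\le1$ in each chart. Let $F$ be the vector with
components $\rho_\alpha$ and $\rho_\alpha(2+y^A_\alpha)$, divided by its length.
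Its components $F_j$ are nonnegative. At each point some $\rho_\alpha$ is
bounded from below, and the coordinates $y^A_\alpha$ can then be recovered from
ratios of components. Hence
\begin{equation}\label{F}
 |F(y)-F(y')|\ge c\min\big(1,d_{\tilde h}(y,y')\big)\,.
\end{equation}
We set $\Psi_0=(F_j\Xi)_j$. Only boundedly many components are nonzero at any
point, so $\Psi_0=\cO(1)$. As $|F|=1$, the tuple $\Psi_0$ again satisfies
\eqref{Xi}. This gives $|\Psi_0|=1$ and
\[
 \ip{\Gamma\cD_A\Psi_0}{\Psi_0}
 =\mathrm{Re}\tr\big(\Gamma(\cD_A\Psi_0)\Psi_0^*\big)=0\,.
\]

It remains to check \eqref{sep}. The norm of the $j$-th block of $\Phi(q)$ is
$x^{-1/2}F_j(y)$. By \eqref{F},
\begin{equation}\label{sep1}
 |\Phi(q)-\Phi(q')|\ge\big|x^{-1/2}F(y)-x'^{-1/2}F(y')\big|
 \ge c\,x^{-1/2}\min(1,d_1)\,,
\end{equation}
where $d_1=|\log(x/x')|+d_{\tilde h}(y,y')$. This settles the claim unless $d_1$
is small. In that case $q$ and $q'$ lie in a common chart, in which
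$\Phi=x^{-1/2}a^{-1}\Psi_0(y)$. The element $\Gamma=a^{-1}-a'^{-1}$ of $\bS$ is
even, and the vector $1+c_n$ lies in the $+1$-eigenspace of $c_n$. Since even
and odd elements are orthogonal, $|\Gamma(1+c_n)|=|\Gamma|\,|1+c_n|$. By
\eqref{Xi}, $r|\Gamma\Psi_0|^2$ is the squared Hilbert-Schmidt norm of $\Gamma$
on that eigenspace, so $|\Gamma\Psi_0|\ge r^{-1/2}|\Gamma|$. Consequently
\begin{equation}\label{sep2}
 |\Phi(q)-\Phi(q')|\ge x^{-1/2}\big(c\,d_G(a,a')-Cd_1\big)\,.
\end{equation}
Adding a large multiple of \eqref{sep1} to \eqref{sep2} gives \eqref{sep}.
\qed

\begin{thebibliography}{99}

\bibitem{ACF} L.~Andersson, P.T.~Chru\'sciel and H.~Friedrich, \emph{On the
regularity of solutions to the Yamabe equation and the existence of smooth
hyperboloidal initial data for Einstein's field equations}, Commun. Math. Phys.
\textbf{149} (1992), 587--612.

\bibitem{AD} L.~Andersson and M.~Dahl, \emph{Scalar curvature rigidity for
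asymptotically locally hyperbolic manifolds}, Ann. Global Anal. Geom.
\textbf{16} (1998), 1--27.

\bibitem{BaH} C.~B\"ar and B.~Hanke, \emph{Boundary conditions for scalar
curvature}, in: Perspectives in Scalar Curvature, Vol.~2, World Scientific,
2023, arXiv:2012.09127.

\bibitem{BF} H.~Bray and F.~Finster, \emph{Curvature estimates and the positive
mass theorem}, Commun. Anal. Geom. \textbf{10} (2002), 291--306.

\bibitem{BH} S.~Brendle and P.-K.~Hung, \emph{Systolic inequalities and the
Horowitz-Myers conjecture}, arXiv:2406.04283.

\bibitem{Buser} P.~Buser, \emph{Geometry and spectra of compact Riemann
surfaces}, Birkh\"auser, 1992.

\bibitem{CS} M.C.N.~Cheng and K.~Skenderis, \emph{Positivity of energy for
asymptotically locally AdS spacetimes}, JHEP \textbf{08} (2005), 107.

\bibitem{CD} P.T.~Chru\'sciel and E.~Delay, \emph{On asymptotically locally
hyperbolic metrics with negative mass}, SIGMA \textbf{19} (2023), 005.

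\bibitem{CDW} P.T.~Chru\'sciel, E.~Delay and R.~Wutte, \emph{Hyperbolic energy
and Maskit gluings}, Adv. Theor. Math. Phys. \textbf{27} (2023), 1333--1403,
arXiv:2112.00095.

\bibitem{CH} P.T.~Chru\'sciel and M.~Herzlich, \emph{The mass of asymptotically
hyperbolic Riemannian manifolds}, Pacific J. Math. \textbf{212} (2003),
231--264.

\bibitem{CW} P.T.~Chru\'sciel and R.~Wutte, \emph{Positivity of holographic
energy}, arXiv:2604.08183.

\bibitem{Gravel} K.~Gravel, \emph{Uniqueness results for static asymptotically
locally hyperbolic (ALH) manifolds}, arXiv:2611.31474.

\bibitem{HM} G.T.~Horowitz and R.C.~Myers, \emph{The AdS/CFT correspondence and
a new positive energy conjecture for general relativity}, Phys. Rev. D
\textbf{59} (1999), 026005.

\bibitem{LM} H.B.~Lawson and M.-L.~Michelsohn, \emph{Spin geometry}, Princeton
University Press, 1989.

\bibitem{LN} D.A.~Lee and A.~Neves, \emph{The Penrose inequality for
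asymptotically locally hyperbolic spaces with nonpositive mass}, Commun. Math.
Phys. \textbf{339} (2015), 327--352.

\bibitem{Marolf} D.~Marolf, \emph{Black holes, AdS, and CFTs}, Gen. Relativ.
Gravit. \textbf{41} (2009), 903--917.

\bibitem{NR} M.S.~Narasimhan and S.~Ramanan, \emph{Existence of universal
connections}, Amer. J. Math. \textbf{83} (1961), 563--572.

\bibitem{Wang} X.~Wang, \emph{The mass of asymptotically hyperbolic manifolds},
J. Differential Geom. \textbf{57} (2001), 273--299.

\bibitem{Witten} E.~Witten, \emph{A new proof of the positive energy theorem},
Commun. Math. Phys. \textbf{80} (1981), 381--402.

\end{thebibliography}
\end{document}
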